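\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mult}{\mathsf{m}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of stationary measures via skew balls]{Rigidity of stationary measures for smooth group actions via skew balls: zero Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
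Let $\mu$ be a finitely supported probability measure on the group of $C^2$ diffeomorphisms of a closed manifold. Let $\nu$ be an ergodic stationary measure with positive top Lyapunov exponent and strongly irreducible derivative cocycle. We prove that $\nu$ is finitely supported or absolutely continuous. The dimension is arbitrary, zero exponents are allowed, and no volume need be preserved. As a consequence, this dichotomy holds for the invariant measures of every small nonlinear perturbation of a Zariski dense action on a compact quotient of a simple Lie group. We run an exponential drift along sets of words resembling the skew balls of Gorodnik--Weiss and Lin--Sarkar, and conclude with a theorem of De Philippis--Rindler.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $M$ be a closed smooth manifold of dimension $d$ and $\mu$ be a probability measure on $\Diff^2(M)$ with finite support $S$. A probability measure $\nu$ on $M$ is \emph{stationary} if $\nu = \sum_{s \in S} \mu(s) s_*\nu$. Invariant measures are examples. Classifying such measures is the usual first step towards describing orbits.

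For algebraic actions on homogeneous spaces there are classification theorems of Ratner \cite{Rat91}, Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM11}, and Benoist--Quint \cite{BQ11}. From Ratner's theorem, Gorodnik--Weiss \cite{GW07} derived the limiting distribution of dense lattice orbits, and Lin--Sarkar \cite{LS24} made that derivation effective. For nonlinear actions, the basic result is the following. We write $\lambda_1 \geq \dotsb \geq \lambda_d$ for the Lyapunov exponents of an ergodic stationary measure.

\begin{theorem}[Brown--Rodriguez Hertz \cite{BRH17}]
Let $d = 2$ and $\nu$ be an ergodic stationary measure with $\lambda_1 > 0 > \lambda_2$. Then the stable direction is nonrandom, or $\nu$ is finitely supported, or $\nu$ is a fiberwise SRB measure.
\end{theorem}

Brown--Lee--Obata--Ruan \cite{BLOR25} gave sufficient conditions under which such measures on surfaces are absolutely continuous. Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFR25} extended the theory to $C^\infty$ diffeomorphisms in all dimensions by the factorization method of Eskin--Mirzakhani \cite{EM18}. To reach a classification they need hypotheses which exclude zero exponents.

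To our knowledge, the classification in the presence of zero exponents has been open. This case is hard to avoid. Zero exponents occur for every action by translations on a quotient of a semisimple Lie group. They are also forced whenever $d$ is odd, $\mu$ is symmetric, and $\nu$ is invariant. In this paper we settle it for strongly irreducible measures. We begin with a concrete setting, where no hypothesis on the cocycle remains to be checked, and then state the general theorem.

\subsection{Special theorems: perturbations of homogeneous actions}

\begin{theorem}
\label{thm:Perturbation}
Let $G$ be a noncompact connected real algebraic group with simple Lie algebra and $\Lambda < G$ be a cocompact lattice. Let $g_1, \dotsc, g_r \in G$ generate a Zariski dense subgroup. Let $f_1, \dotsc, f_r \in \Diff^2(G/\Lambda)$ be sufficiently $C^1$-close to the translations by $g_1, \dotsc, g_r$. Then, every ergodic $\langle f_1, \dotsc, f_r\rangle$-invariant probability measure is finitely supported or absolutely continuous.
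\end{theorem}

The maps $f_i$ need not preserve a volume. For the translations themselves, the result is contained in \cite{BQ11}.

The theorem has a dual form. Let $G = \SL_2(\R)$ and let $\Gamma < G$ be a free lattice with basis $g_1, \dotsc, g_r$. Any $f = (f_1, \dotsc, f_r)$ defines an action of $\Gamma$ on $G/\Lambda$, and $G$ acts from the right on the suspension $X_f = \Gamma \backslash (G \times G/\Lambda)$. For the unperturbed $f$, this is the action of the diagonal subgroup on a quotient of $\SL_2(\R) \times \SL_2(\R)$, one of the two model cases of \cite{LS24}. The $G$-invariant probability measures on $X_f$ correspond to the $\Gamma$-invariant ones on $G/\Lambda$. We therefore obtain the following nonlinear form of Ratner's dichotomy.

\begin{corollary}
For $f$ as in Theorem~\ref{thm:Perturbation}, every ergodic $\SL_2(\R)$-invariant probability measure on $X_f$ is carried by a periodic orbit or is absolutely continuous.
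\end{corollary}

\subsection{General theorem}
We call $\nu$ \emph{irreducible} if there is no measurable field $x \mapsto V(x)$ of nonzero proper subspaces of $T_xM$ such that $Ds(x)V(x) = V(sx)$ for all $s \in S$ and $\nu$-a.e.\ $x$. We call it \emph{strongly irreducible} if there is no such field of nonempty finite sets of nonzero proper subspaces.

\begin{theorem}
\label{thm:Main}
Let $\nu$ be an ergodic stationary measure with $\lambda_1 > 0$. Suppose that at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The measure $\nu$ is strongly irreducible.
\item The measure $\nu$ is irreducible and $\lambda_1 > \lambda_2$.
\end{enumerate}
Then, $\nu$ is finitely supported or absolutely continuous.
\end{theorem}

Nothing is assumed about the signs of the other exponents or about their sum.

\begin{corollary}
\label{cor:Conservative}
Suppose that $S$ preserves a smooth volume. Let $\nu$ be a strongly irreducible ergodic stationary measure with some nonzero exponent. Then, $\nu$ is invariant, and it is either finitely supported or the normalized volume on an invariant set.
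\end{corollary}

We call $\mu$ \emph{uniformly expanding in dimension $k$} if there is $n \in \N$ such that $\int \log \det(Dh|_V) \, d\mu^{*n}(h) > 0$ for all $k$-planes $V$ tangent to $M$. By compactness, this condition is $C^1$-open.

\begin{corollary}
\label{cor:UE}
Suppose that $d \geq 2$ and that $\mu$ is symmetric and uniformly expanding in dimensions $1, \dotsc, d - 1$. Then, every ergodic $\langle S\rangle$-invariant probability measure is finitely supported or absolutely continuous.
\end{corollary}

\subsection{On the hypotheses}
Neither kind of hypothesis in Theorem~\ref{thm:Main} can be dropped. Volume on an invariant submanifold is singular and reducible. The stationary measure of a Schottky group on the circle is singular and irreducible, with $\lambda_1 < 0$.

We also record what we do not prove. We do not treat reducible measures, some of which are covered by \cite{BRH17,BEFR25}. We do not prove that the absolutely continuous measure is unique. In Theorem~\ref{thm:Perturbation} and Corollary~\ref{cor:UE} we verify irreducibility only for invariant measures, so we obtain no classification of orbit closures.

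\subsection{Outline of the proof of Theorem~\ref{thm:Main}}
The scheme of \cite{GW07,LS24} has three features. A duality turns a question about orbits into an average over a \emph{skew ball}. The Busemann function tells where the skew ball lies. Skew balls at nearby base points are sandwiched between one another, so that one average serves both points. Those papers feed measure rigidity into this scheme. Our proof of measure rigidity has analogues of the three features, with no ambient Lie group. There are five parts.

\begin{enumerate}[label=Part \arabic*.]
\item We consider the logarithmic Jacobian along the most expanded subspace, and we compare its values at nearby points. This is the analogue of \cite[\S 3 and \S 6]{LS24}.
\item We find typical points which are arbitrarily close but are not asymptotic in the past. The analogous step in \cite{BQ11} uses a uniform recurrence estimate, which we replace by a blow-up of the diagonal.
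\item A duality identity, in the role of \cite[\S 7]{LS24}, shows that for most points \emph{all} the relevant skew annuli lie mostly in a given set of large measure.
\item We move a pair from Part~2 into the past and return along a random word in a common skew annulus. This gives translation invariance of the leafwise measures on the strongest unstable leaves. The argument is the exponential drift of Benoist--Quint \cite{BQ11}. Sliding the starting time to make several times good at once is an idea from \cite{Lin06,EM18}.
\item By Part~4, $\nu$ is an integral of absolutely continuous measures on curves, so its decomposability bundle \cite{AM16} is nonzero. We observe that this bundle is invariant. It is therefore all of $TM$, and \cite{DR16} gives absolute continuity.
\end{enumerate}

Part~5 is the reason that zero exponents cause no difficulty. We never need to produce invariance along any Oseledets space other than the first.

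\subsection{Notation}
We write $f \ll g$ or $f = O(g)$ if $|f| \leq Cg$, and $f \asymp g$ if $f \ll g \ll f$. For a linear map $L$, we write $\|L\|_{\min} = \inf_{|u| = 1}|Lu|$. For measures, $\propto$ means equality up to a positive scalar.

\subsection{Organization of the paper}
Section~\ref{sec:Preliminaries} sets up the skew products. Sections~\ref{sec:Busemann}--\ref{sec:Drift} carry out Parts~1--4. Section~\ref{sec:General} contains Part~5 and the proofs of the remaining statements.

\section{Preliminaries}
\label{sec:Preliminaries}
An ergodic stationary measure with an atom is carried by its finitely many atoms of largest mass. Hence, until Subsection~\ref{subsec:Corollaries}, we assume that $\nu$ is non-atomic and satisfies the hypotheses of Theorem~\ref{thm:Main}. Put $\lambda = \lambda_1$ and $\epsilon = \lambda/100$. Let $\mult$ be the multiplicity of $\lambda$.

Embed $M$ smoothly in some $\R^D$, use the induced metric, and let $\pi_M$ be the nearest point projection. For $x \in M$, we regard $Df(x)$ as the $D \times D$ derivative of $f \circ \pi_M$. For all $s \in S$ and $x, x' \in M$, we have
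\begin{equation}
\label{eqn:C2}
|sx' - sx - Ds(x)(x' - x)| \ll |x' - x|^2, \qquad \|Ds(x') - Ds(x)\| \ll |x' - x|.
\end{equation}

\subsection{Skew products}
Let $B = S^\N$ and $\PP = \mu^{\N}$. For $a \in B$, write $h_i = h_i(a) = a_i \cdots a_1$. For $\PP$-a.e.\ $b$, the limit measure $\nu_b = \lim_n (b_1 \cdots b_n)_*\nu$ exists. We have $\nu = \int \nu_b \, d\PP$ and $\nu_{(s, b)} = s_*\nu_b$ (see \cite{BQ16}). Define
\begin{align*}
\Omega &= B \times M, & \hat{\nu} &= \int \delta_b \times \nu_b \, d\PP(b), & T(b, x) &= ((b_2, b_3, \dotsc), b_1^{-1}x).
\end{align*}
The map $T$ preserves $\hat{\nu}$ and is ergodic. Its natural extension is $\hat{T}(a, z) = ((b_1, a), Tz)$ on $(B \times \Omega, \PP \times \hat{\nu})$, where $z = (b, x)$. We think of $b$ as the past and $a$ as the future.

A word $h = a_j \cdots a_1$ has weight $\mu(h) = \prod_i \mu(a_i)$. It acts on $\Omega$ by
\[
h \cdot (b, x) = ((a_j, \dotsc, a_1, b), hx),
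\]
so that $T^j(h \cdot z) = z$. For all nonnegative $f$ and $g$, we have
\begin{equation}
\label{eqn:Transfer}
\int f \cdot (g \circ T) \, d\hat{\nu} = \int g(z) \sum_{s \in S} \mu(s) f(s \cdot z) \, d\hat{\nu}(z).
\end{equation}
For $z = (b, x)$, put $x_n = (b_1 \cdots b_n)^{-1}x$ and
\[
L_{p, q}(z) = Db_{p + 1}(x_{p + 1}) \cdots Db_q(x_q) \qquad \text{for } 0 \leq p \leq q,
\]
with $L_{q, q} = I$. Let $A^n(z): T_xM \to T_{x_n}M$ be the inverse of $L_{0, n}(z)$ on tangent spaces.

By the Oseledets theorem, $T_xM = E(z) \oplus F(a, x)$ almost everywhere. Here $E(z)$ is the $\mult$-dimensional space on which $A^n(z)$ has exponent $-\lambda$, and $F(a, x)$ consists of the vectors with exponent less than $\lambda$ under $Dh_i(x)$. Let $P_{a, z}$ be the projection onto $E(z)$ along $F(a, x)$. By the usual temperedness estimates, for a.e.\ $z$ there is $C$ such that
\begin{equation}
\label{eqn:Pesin}
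\|L_{p, q}(z)\| \leq Ce^{\lambda(q - p) + \epsilon q}, \qquad \|A^q(z)|_{E(z)}\| \leq Ce^{-(\lambda - \epsilon)q}
\end{equation}
for all $0 \leq p \leq q$. We work on a conull set $\Omega_0 = T^{-1}\Omega_0$ where these statements hold, and we shrink it when needed.

\begin{lemma}
\label{lem:Nonrandom}
Let $F_0(a, x) \subsetneq T_xM$ be a measurable family of subspaces with $Da_1(x)F_0(a, x) = F_0((a_2, a_3, \dotsc), a_1x)$. Then, for $\nu$-a.e.\ $x$ and all nonzero $u \in T_xM$, we have $\PP\{a: u \notin F_0(a, x)\} > 0$.
\end{lemma}

\begin{proof}
Let $V(x)$ be the subspace of vectors which lie in $F_0(a, x)$ for a.e.\ $a$. Then $Ds(x)V(x) \subset V(sx)$ for all $s \in S$. By stationarity and ergodicity, $\dim V$ is a.e.\ constant, so these containments are equalities. Irreducibility gives $V = 0$.
\end{proof}

\subsection{Busemann cocycle and skew balls}
For a word $h$ and $z \in \Omega_0$, define
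\begin{align*}
\beta(h, z) &= \frac{1}{\mult}\log\det\bigl(Dh(x)|_{E(z)}\bigr), & \beta_n(z) &= \beta(b_1 \cdots b_n, T^nz).
\end{align*}
Then $\beta_n$ is an additive cocycle over $T$ with bounded increments, and we may assume that $\beta_n/n \to \lambda$ on $\Omega_0$. For translations on $G/\Lambda$, it agrees up to a bounded error with the highest root evaluated on the Busemann function of \cite[\S 2.1]{LS24}.

The \emph{skew ball} of radius $\ell$ at $z$ is the set of words $h$ with $\beta(h, z) \leq \ell$. We will use the corresponding \emph{skew annuli}
\[
\mathcal{A}_{\ell, W}[z] = \{h: |\beta(h, z) - \ell| \leq W\}.
\]

\section{Estimates for the Busemann cocycle}
\label{sec:Busemann}

\subsection{Bounded distortion}
We first show that $\beta$ controls the whole derivative. The proof adapts the martingale argument of Furstenberg and Guivarc'h--Raugi (see \cite[Chapter 4]{BQ16}).

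\begin{lemma}
\label{lem:Distortion}
There are compact sets $Y \subset M$ of measure arbitrarily close to $1$ such that, for a.e.\ $(a, z)$, we have
\[
\sup_{i:\, h_ix \in Y} \frac{\|Dh_i(x)\|}{\|Dh_i(x)|_{E(z)}\|_{\min}} < \infty.
\]
\end{lemma}

\begin{proof}
If $\mult = 1$, this holds with $Y = M$ by the Oseledets theorem. So assume that $\nu$ is strongly irreducible. By the Schauder--Tychonoff theorem, there is a measurable family of probability measures $\eta_x$ on the projectivized cotangent spaces with
\[
\eta_x = \sum_{s \in S} \mu(s) (Ds(x)^*)_*\eta_{sx}.
\]

We claim that $\eta_x$ almost surely gives no mass to any proper subspace. Otherwise, take the least dimension $k < d$ in which a subspace is charged with positive probability. Let $m(x)$ be the largest mass of a $k$-dimensional subspace. Then $m(x) \leq \sum_s \mu(s)m(sx)$, so $m$ is a.e.\ constant. Hence $(Ds(x)^*)^{-1}$ sends the finitely many subspaces of mass $m$ at $x$ to subspaces of mass $m$ at $sx$. Their number is a.e.\ constant by the same reasoning. Their annihilators then contradict strong irreducibility.

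Let $Y$ be a compact set of positive measure on which $\eta_x$ is continuous and has the claimed property. Lusin's theorem provides such sets of measure close to $1$. The martingale $(Dh_i(x)^*)_*\eta_{h_ix}$ converges almost surely to a measure $\eta_{a, x}$. Let $F_0(a, x)$ be the annihilator of the span of its support. This is an equivariant family of proper subspaces.

Suppose that $h_ix \to y$ in $Y$ and $Dh_i(x)/\|Dh_i(x)\| \to L$ along a subsequence. Since $\eta_y$ does not charge $\ker L^*$, we have $\eta_{a, x} = (L^*)_*\eta_y$. Hence $\ker L = F_0(a, x)$ for every such limit $L$. It is therefore enough to prove that $F_0 = F$, because $E(z)$ is complementary to $F$.

If $u \notin F_0$, then $|Dh_iu| \asymp \|Dh_i\|$ along the returns to $Y$. So $F \subset F_0$. For the converse, we may assume $F_0 \neq 0$. Choose a stationary measure on the unit tangent bundle which projects to $\nu$. Its product with $\PP$ is invariant under the forward skew product. By Lemma~\ref{lem:Nonrandom}, the invariant event $\{u \notin F_0(a, x)\}$ has positive probability. On this event, the subadditive cocycle
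\[
\phi_i = \log\|Dh_i|_{F_0}\| - \log|Dh_iu|
\]
tends to $-\infty$ along the returns to $Y$. So for some $i_0$, the following set has positive measure: $x \in Y$, and $\phi_i \leq -1$ whenever $i \geq i_0$ and $h_ix \in Y$. Almost every point of this set returns to it with positive frequency. Applying subadditivity along returns spaced at least $i_0$ apart gives $\lim \phi_i/i < 0$. Thus, all exponents on $F_0$ are less than $\lambda$ with positive probability, and so almost surely by ergodicity.
\end{proof}

Fix $\chi > 0$ smaller than the gap between $\lambda$ and the next exponent, if there is one.

\begin{definition}
Given $Y$, we call $(a, z)$ \emph{$C$-regular} if $\|P_{a, z}\| \leq C$, $\beta(h_i, z) \to +\infty$, and
\begin{align}
\label{eqn:R1}
\|Dh_i(x)\| &\leq C\|Dh_i(x)|_{E(z)}\|_{\min} && \text{whenever } h_ix \in Y, \\
\label{eqn:R2}
\|Dh_i(x)|_{F(a, x)}\| &\leq Ce^{-\chi i}\|Dh_i(x)|_{E(z)}\|_{\min} && \text{for all } i \geq 0.
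\end{align}
\end{definition}

Almost every $(a, z)$ is $C$-regular for some $C$. For such a point, \eqref{eqn:R2} implies that $\|Dh_i(x)\| \ll_C \|Dh_i(x)|_{E(z)}\|$ for all $i$.

\subsection{Leaves and leafwise measures}
Next we describe the strongest unstable manifolds in linearizing coordinates. Such coordinates are well known (see \cite{KS17}). We include the construction because we need the characterization \eqref{eqn:Characterization}.

\begin{proposition}
\label{pro:Leaves}
Let $z = (b, x) \in \Omega_0$ and $u \in E(z)$. There is a unique point $x' = \Phi_z(u)$ such that the orbit $x_n' = (b_1 \cdots b_n)^{-1}x'$ satisfies
\begin{equation}
\label{eqn:Characterization}
x_n' = x_n + A^n(z)u + O(e^{-3\lambda n/2}).
\end{equation}
The map $\Phi_z: E(z) \to M$ is an injective $C^1$ immersion with $b_1^{-1} \circ \Phi_z = \Phi_{Tz} \circ A^1(z)$. Moreover, if $z' = (b, x') \in \Omega_0$, then the following holds for all $v \in E(z)$.
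\begin{enumerate}
\item The vector $v' = D\Phi_z(u)v$ is the unique one with $A^n(z')v' = A^n(z)v + O(e^{-3\lambda n/2})$.
\item We have $v' \in E(z')$ and $\Phi_{z'}(v') = \Phi_z(u + v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $R > |u|$. We seek an orbit $x_q' = x_q + A^q(z)u + w_q$, for $q \geq q_0$, with $\|w\| := \sup_q e^{3\lambda q/2}|w_q| < R$. Let
\[
Q_q(\xi) = b_q(\pi_M(x_q + \xi)) - x_{q - 1} - Db_q(x_q)\xi.
\]
By \eqref{eqn:Pesin}, $L_{p, q}(z)w_q \to 0$ as $q \to \infty$. So the orbit equations are equivalent to
\[
w_p = \sum_{q > p} L_{p, q - 1}(z)\,Q_q(A^q(z)u + w_q) \qquad \text{for all } p \geq q_0.
\]
At these arguments, $|Q_q| \ll e^{-2(\lambda - \epsilon)q}$ and $\|DQ_q\| \ll e^{-(\lambda - \epsilon)q}$. Hence the right-hand side is a $C^1$ function of $(u, w)$ whose norm and whose derivative in $w$ tend to $0$ as $q_0 \to \infty$. For large $q_0$, it has a unique fixed point $w$, which is $C^1$ in $u$. Since $R$ is arbitrary, this gives existence and uniqueness. Uniqueness gives equivariance.

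Differentiating in $u$ gives the estimate in (1). By \eqref{eqn:Pesin}, no nonzero vector decays faster than $e^{-(\lambda + \epsilon)n}$ under $A^n$. This gives injectivity of $\Phi_z$ and $D\Phi_z$, and the uniqueness in (1). The vector $v'$ has exponent $-\lambda$, so it lies in $E(z')$. Finally, $\Phi_z(u + v)$ satisfies \eqref{eqn:Characterization} for the pair $(z', v')$.
\end{proof}

We use the standard leafwise measures of $\nu_b$ along the leaves $\Phi_z(E(z))$ (see \cite[\S 9]{LY85}, \cite{LQ95,BRH17}). They are Radon measures $\kappa_z$ on $E(z)$, measurable in $z \in \Omega_0$ and defined up to scalars, with the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item We have $0 \in \supp\kappa_z$ and $\kappa_{Tz} \propto A^1(z)_*\kappa_z$.
\item If $z' = (b, \Phi_z(u)) \in \Omega_0$, then $(\Phi_{z'})_*\kappa_{z'} \propto (\Phi_z)_*\kappa_z$.
\item There is a measurable partition of $\Omega$ into subsets of leaves, and the conditional measure of $\hat{\nu}$ on the atom of $z$ is a normalized restriction of $(\Phi_z)_*\kappa_z$.
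\end{enumerate}
We view $\kappa_z$ as a measure on $\R^D$. We normalize it to give integral $1$ to a fixed nonnegative function in $C_{\mathrm{c}}(\R^D)$ which is positive at $0$.

\subsection{Comparison at nearby base points}
The next lemma follows two nearby points until they separate by a definite amount. It will give the sandwich of skew annuli in \eqref{eqn:Sandwich}.

\begin{lemma}
\label{lem:Comparison}
Let $z = (b, x)$ satisfy \eqref{eqn:Pesin} with constant $C$, and let $z' = (b, x')$. Suppose that $j \in \N$ and $\ell \in \R$ satisfy
\[
|x_j' - x_j| \leq Ce^{-\ell}, \qquad \|L_{p, j}(z)\| \leq Ce^{\ell - (\lambda - \epsilon)p} \quad \text{for all } 0 \leq p \leq j.
\]
Then, for all $0 \leq p \leq j$, we have
\begin{align*}
|x_p' - x_p - L_{p, j}(z)(x_j' - x_j)| &\ll_C e^{-3\lambda p/2}, \\
\|L_{p, j}(z') - L_{p, j}(z)\| &\ll_C e^{\ell - 3\lambda p/2}.
\end{align*}
\end{lemma}

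\begin{proof}
Put $\Delta_p = x_p' - x_p$. By \eqref{eqn:C2},
\begin{align}
\notag
\Delta_p - L_{p, j}(z)\Delta_j &= \sum_{p < q \leq j} L_{p, q - 1}(z)\,O(|\Delta_q|^2), \\
\label{eqn:Telescope}
L_{p, j}(z') - L_{p, j}(z) &= \sum_{p < q \leq j} L_{p, q - 1}(z)\,O(|\Delta_q|)\,L_{q, j}(z').
\end{align}
Suppose that $|\Delta_q| \leq 2C^2e^{-(\lambda - \epsilon)q}$ and $\|L_{q, j}(z')\| \leq 2Ce^{\ell - (\lambda - \epsilon)q}$ for all $p < q \leq j$. By \eqref{eqn:Pesin}, the two sums are then $O_C(e^{-(2\lambda - 3\epsilon)p})$ and $O_C(e^{\ell - (2\lambda - 3\epsilon)p})$. If $p$ is at least a constant $p_1 = p_1(C)$, this gives the two supposed bounds for $q = p$ as well. Downward induction proves the lemma for $p \geq p_1$. The remaining steps, at most $p_1$ in number, only change the constants.
\end{proof}

\section{Non-degeneracy of the limit measures}

\begin{proposition}
\label{pro:Pairs}
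Let $\mathcal{E} \subset \Omega$ have positive measure. There exist $(b, x), (b, x') \in \mathcal{E}$ with $|x' - x|$ arbitrarily small and $\limsup_n |x_n' - x_n| > 0$.
\end{proposition}

\begin{proof}
We first show that $\nu_b$ is almost surely non-atomic. Let $\tilde{M}$ be the closure of the set of triples $(x, x', \frac{x' - x}{|x' - x|})$ with $x \neq x'$. It is compact, and it is the union of the off-diagonal part of $M \times M$ and the unit tangent bundle. Each $s \in S$ extends to $\tilde{M}$. The cocycle
\[
c(s, x, x') = \log\frac{|sx' - sx|}{|x' - x|}
\]
extends continuously, with value $\log|Ds(x)u|$ at a unit vector $u$.

Since $\nu$ is non-atomic, $\nu \times \nu$ is a measure on $\tilde{M}$. Let $\tilde{\nu}$ be a limit point of $\frac{1}{n}\sum_{i < n}\mu^{*i} * (\nu \times \nu)$. It is stationary and projects to $\int \nu_b \times \nu_b \, d\PP$. The integral $I = \iint c \, d\mu \, d\tilde{\nu}$ is a limit of expectations of the variables
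\[
\frac{1}{n}\log\frac{|h_nx' - h_nx|}{|x' - x|}.
\]
These are uniformly bounded and have nonpositive upper limit, so $I \leq 0$.

Off the diagonal, $c$ is a bounded coboundary and contributes $0$ to $I$. Let $t$ be the mass of the unit tangent bundle. Almost every ergodic component of that part of $\tilde{\nu}$ projects to $\nu$. Its integral of $c$ is the almost sure exponent of $|Dh_nu|$, which is $\lambda$ by Lemma~\ref{lem:Nonrandom} applied to $F$. Thus $I = t\lambda$, and so $t = 0$. This says that $\nu_b$ is almost surely non-atomic.

The measure $\int \delta_b \times \nu_b \times \nu_b \, d\PP$ is invariant under the diagonal action of $T$ and gives no mass to $\{x = x'\}$. By Poincar\'e recurrence, $\limsup_n|x_n' - x_n| > 0$ almost everywhere. For every $\delta > 0$, the pairs in $\mathcal{E}$ with $|x' - x| < \delta$ have positive measure. The proposition follows.
\end{proof}

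\section{Duality and averages over skew annuli}
For a Borel set $K \subset \Omega$ and $W > 0$, define
\[
\mathcal{M}_{K, W}(z) = \sup_{n \geq 0} \sum_{h \in \mathcal{A}_{\beta_n(z), W}[T^nz]} \mu(h)\,\mathbf{1}_{\Omega \setminus K}(h \cdot T^nz).
\]
The $n$-th annulus consists of the words which take $T^nz$ back to the level of $z$, up to an error $W$. The following estimate is in the spirit of Hopf's maximal inequality.

\begin{proposition}
\label{pro:Maximal}
Fix $W, \rho > 0$. Then, $\hat{\nu}\{\mathcal{M}_{K, W} > \rho\} \to 0$ as $\hat{\nu}(K) \to 1$.
\end{proposition}

\begin{proof}
The map $\tilde{T}(z, t) = (Tz, t - \beta_1(z))$ preserves the measure $\hat{\nu} \times dt$ on $\Omega_0 \times \R$. Define
\[
\mathcal{G}f(z, t) = \sum_h \mu(h) f(h \cdot z, t + \beta(h, z)),
\]
where the sum runs over all words, including the empty one. Iterating \eqref{eqn:Transfer} gives the duality identity
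\begin{equation}
\label{eqn:Duality}
\int f \cdot \sum_{n \geq 0} g \circ \tilde{T}^n = \int g \cdot \mathcal{G}f \qquad \text{for all } f, g \geq 0.
\end{equation}

Let $K_0$ be the set of $z$ with $\beta_n(z) > 1$ for all $n \geq n_0$. Its measure tends to $1$ as $n_0 \to \infty$. Let $f_0$ and $f$ be the indicator functions of $K_0 \times [0, 1]$ and $(\Omega \setminus K) \times [-W - 1, W + 1]$, respectively. Any two visits of a $\tilde{T}$-orbit to $K_0 \times [0, 1]$ are fewer than $n_0$ steps apart. Since $\mathcal{G}f_0$ is the expected number of visits along a random backward orbit, $\mathcal{G}f_0 \leq n_0$.

Let $\mathcal{B}_R = \{\mathcal{G}f > \rho,\ t \geq -R\}$. As $\beta_n \to +\infty$, each forward orbit which meets $\mathcal{B}_R$ has a last visit to it. Let $g$ be the indicator function of the set of last visits. Then $\sum_n g \circ \tilde{T}^n$ is the indicator function of the set $\mathcal{H}_R$ of points whose forward orbit meets $\mathcal{B}_R$. Using \eqref{eqn:Duality} twice,
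\[
\int_{\mathcal{H}_R} f_0 = \int g \cdot \mathcal{G}f_0 \leq \frac{n_0}{\rho}\int g \cdot \mathcal{G}f \leq \frac{n_0}{\rho}\int f.
\]
If $\mathcal{M}_{K, W}(z) > \rho$, then $\{z\} \times [0, 1] \subset \mathcal{H}_R$ for all large $R$. Therefore,
\[
\hat{\nu}(K_0 \cap \{\mathcal{M}_{K, W} > \rho\}) \leq n_0\rho^{-1}(2W + 2)\,\hat{\nu}(\Omega \setminus K).
\]
We conclude by letting first $\hat{\nu}(K) \to 1$ and then $n_0 \to \infty$.
\end{proof}

\section{Invariance of leafwise measures from averages over skew annuli}
\label{sec:Drift}
Let $\Sigma(z) < E(z)$ be the closed subgroup of translations which preserve $\kappa_z$ up to a scalar. By (L1), $\Sigma(Tz) = A^1(z)\Sigma(z)$.

\begin{theorem}
\label{thm:Drift}
For a.e.\ $z$, the group $\Sigma(z)$ is a nonzero linear subspace.
\end{theorem}

\begin{proof}
Suppose that $\Sigma$ differs from its identity component $\Sigma^\circ$ with positive probability. The distance from $\Sigma \setminus \Sigma^\circ$ to $\Sigma^\circ$ is then a positive function which tends to $0$ along $T$-orbits by \eqref{eqn:Pesin}. This contradicts Poincar\'e recurrence, so $\Sigma$ is almost surely a subspace. By ergodicity, it remains to derive a contradiction from the assumption that $\Sigma = \{0\}$ almost everywhere.

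\medskip
\noindent\textit{Step 1. Choosing the constants.}

Fix $W_1 \geq \lambda$ such that each $s \in S$ is $e^{W_1/2}$-bi-Lipschitz for the Euclidean distance. Put $\sigma = \lambda/(300W_1)$. We make the following choices in order, so that each of the four conditions on $(a, y) \in B \times \Omega$ fails on a set of measure less than $\sigma$.
\begin{enumerate}[label=(G\arabic*)]
\item Choose $\delta, \rho > 0$ for the condition that $\PP\{a': |P_{a', y}u| > \delta\} > 4\rho$ for all unit tangent vectors $u$ at $y$.
\item Choose $Y$ as in Lemma~\ref{lem:Distortion} and a constant $C_1$. Let $K_1$ be the set of points of $\Omega_0 \cap (B \times Y)$ satisfying \eqref{eqn:Pesin} with constant $C_1$. The condition is that $y \in K_1$ and $\mathcal{M}_{K_1, W_1}(y) \leq \rho$.
\item Choose $C_2$ for the condition that $(a, y)$ is $C_2$-regular and that $(a', y)$ is $C_2$-regular with probability at least $1 - \rho$.
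\item Let $W \geq W_1$ be the constant found in Step~4, which depends only on the preceding choices. Choose a compact set $K \subset \Omega_0$ on which $E$ and $\kappa$ are continuous and $\Sigma = \{0\}$. The condition is that $y \in K$ and $\mathcal{M}_{K, W}(y) \leq \rho/2$.
\end{enumerate}
For (G1), note that the sets $\{u: \PP\{|P_{a', y}u| > 1/i\} > 1/i\}$ are open and increase with $i$. They cover the unit sphere by Lemma~\ref{lem:Nonrandom}, so one of them is the whole sphere. For (G2) and (G4), we use Proposition~\ref{pro:Maximal} and Lusin's theorem.

Below, the constants implicit in $\ll$ and $\asymp$ do not depend on $W$ or $K$.

\medskip
\noindent\textit{Step 2. Choosing a pair and two times.}

By the theorems of Birkhoff and Egorov, there is a set $\mathcal{E} \subset \Omega_0$ of positive measure with the following properties. On $\mathcal{E}$, the estimates \eqref{eqn:Pesin} hold with a single constant, and $\beta_n/n \to \lambda$ uniformly. Moreover, each $z \in \mathcal{E}$ has a future $a^z \in B$ such that $\hat{T}^i(a^z, z)$ satisfies (G1)--(G4) for all but $4\sigma n$ of the indices $i \leq n$, once $n$ exceeds a fixed threshold.

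Take a sequence of pairs $z = (b, x)$, $z' = (b, x')$ in $\mathcal{E}$ from Proposition~\ref{pro:Pairs}, with $|x' - x| \to 0$. The symbol $o(\cdot)$ refers to this sequence. Put
\[
\psi(i) = \beta_i(z) + \log|x_i' - x_i|.
\]
The increments of $\psi(i)$ and $\beta_i(z)$ are at most $W_1$ in absolute value, and $\psi(0) \to -\infty$. Let $N$ be the first index with $\psi(N) \geq \lambda N/2$. It exists because $\limsup|x_i' - x_i| > 0$, and $N \to \infty$ along the sequence.

For each $t \in [\lambda N/8, \lambda N/4]$, there are $k, n < N$ with
\[
|\beta_k(z) - t| \leq W_1, \qquad |\psi(n) - t| \leq W_1.
\]
Call $i \leq N$ \emph{bad} if $\hat{T}^i(a^z, z)$ or $\hat{T}^i(a^{z'}, z')$ violates one of (G1)--(G4). There are at most $8\sigma N$ bad indices. Each can serve as $k$ or $n$ only for a set of $t$ of length at most $4W_1$. Since $32W_1\sigma < \lambda/8$, we can choose $t$ so that neither $k$ nor $n$ is bad.

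We have $k = t/\lambda + o(N)$. Also, $\psi(n) < \lambda n/2$ gives $n \geq 2t/\lambda - O(1)$. Hence both $k$ and $n - k$ are at least $N/8 - o(N)$. Define
\[
y = T^nz, \qquad y' = T^nz', \qquad r = x_n' - x_n, \qquad \ell = \beta_n(z) - \beta_k(z).
\]
Then $\ell = \lambda(n - k) + o(N) \to \infty$. By the choice of $k$, $n$ and the definition of $N$,
\begin{equation}
\label{eqn:Close}
|r| \asymp e^{-\ell}, \qquad |x_q' - x_q| \leq e^{-\lambda N/16 + o(N)} \quad \text{for all } k \leq q \leq n.
\end{equation}

\medskip
\noindent\textit{Step 3. Comparison along the old word.}

Let $\Pi: E(y) \to E(y')$ be the orthogonal projection. Since $y, y' \in K$ and their distance tends to $0$, we have $\|\Pi - I\| = o(1)$ on $E(y)$. Define the following maps on $E(y)$:
\[
X = e^{-\ell}L_{k, n}(z), \qquad X' = e^{-\ell}L_{k, n}(z')\Pi.
\]
Their images are $E(T^kz)$ and $E(T^kz')$. The point $\hat{T}^n(a^z, z)$ is $C_2$-regular, its future begins with $b_n, \dotsc, b_{k + 1}$, and $x_k \in Y$. So \eqref{eqn:R1} gives $\|L_{k, n}(z)\| \ll e^\ell$ and $\|X\| \asymp \|X\|_{\min} \asymp 1$.

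The identity \eqref{eqn:Telescope}, together with \eqref{eqn:Pesin} and \eqref{eqn:Close}, gives
\[
\|L_{k, n}(z') - L_{k, n}(z)\| \leq e^{\lambda(n - k) + 2\epsilon N - \lambda N/16 + o(N)} = o(e^\ell).
\]
Therefore,
\begin{equation}
\label{eqn:Old}
\|X' - X\| = o(1), \qquad \beta_{n - k}(T^kz') = \ell + o(1).
\end{equation}

\medskip
\noindent\textit{Step 4. Choosing a new word in both skew annuli.}

Let $\bar{r}$ be the orthogonal projection of $r$ to $T_{x_n}M$, so that $|\bar{r}| \asymp |r|$. For $a \in B$, let $j$ be the first index with $\beta(h_j, y) \geq \ell$, and put
\[
w = h_j \cdot y, \qquad w' = h_j \cdot y'.
\]
Then $h_j \in \mathcal{A}_{\ell, W_1}[y]$ and $j \gg \ell$. Call $a$ \emph{admissible} if $(a, y)$ is $C_2$-regular, $|P_{a, y}\bar{r}| > \delta|\bar{r}|$, and $w \in K_1$. By (G1) and (G3) at $y$, and (G2) at $T^kz$, this has probability greater than $2\rho$.

Let $a$ be admissible. Define the following maps on $E(y)$:
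\[
Z = e^{-\ell}L_{0, j}(w), \qquad Z' = e^{-\ell}L_{0, j}(w')\Pi.
\]
Their images are $E(w)$ and $E(w')$. By \eqref{eqn:R1}, $\|Z\| \asymp \|Z\|_{\min} \asymp 1$. By \eqref{eqn:R2} and $w \in K_1$, for all $0 \leq p \leq j$ we have
\[
\|L_{p, j}(w)\| \ll \|L_{p, j}(w)|_{E(y)}\| = e^\ell\|A^p(w)Z\| \ll e^{\ell - (\lambda - \epsilon)p}.
\]
Thus Lemma~\ref{lem:Comparison} applies to $w$ and $w'$. Its second estimate gives, for each fixed $p$ and uniformly in admissible $a$,
\begin{equation}
\label{eqn:Derivative}
\|A^p(w')Z' - A^p(w)Z\| \ll e^{-3\lambda p/2} + o(1).
\end{equation}

Put $u = L_{0, j}(w)P_{a, y}\bar{r} \in E(w)$. Then $|u| \asymp e^\ell|r| \asymp 1$. For fixed $p$, the estimate \eqref{eqn:R2} shows that the component of $\bar{r}$ in $F(a, x_n)$ contributes $o(1)$ to $L_{p, j}(w)r$. Let $\xi_p$ and $\xi_p'$ be the $M$-coordinates of $T^pw$ and $T^pw'$. The first estimate of Lemma~\ref{lem:Comparison} then gives
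\begin{equation}
\label{eqn:Displacement}
|\xi_p' - \xi_p - A^p(w)u| \ll e^{-3\lambda p/2} + o(1).
\end{equation}

By \eqref{eqn:Pesin}, $\|A^p(w)Z\|_{\min} \gg e^{-(\lambda + \epsilon)p}$. Taking one large fixed $p$ in \eqref{eqn:Derivative}, we obtain $\|Z'\| \asymp \|Z'\|_{\min} \asymp 1$ far enough along the sequence. Hence $\beta(h_j, y') = \ell + O(1)$. In view of \eqref{eqn:Old}, there is $W \geq W_1$, depending only on the choices in (G1)--(G3), such that
\begin{equation}
\label{eqn:Sandwich}
h_j \in \mathcal{A}_{\beta_{n - k}(T^kz), W}[y] \cap \mathcal{A}_{\beta_{n - k}(T^kz'), W}[y'] \qquad \text{for all admissible } a.
\end{equation}
This is the constant $W$ in (G4).

Now apply (G4) at $T^kz$ and at $T^kz'$. The probability that $a$ is admissible and that $w$ or $w'$ lies outside $K$ is at most $\rho$. So we can fix an admissible $a$ with $w, w' \in K$.

\medskip
\noindent\textit{Step 5. Passing to the limit.}

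Identify each $E(y)$ isometrically with $\R^\mult$. Pass to a subsequence along which all the objects converge. By \eqref{eqn:Close}, the points $T^kz$ and $T^kz'$ have a common limit $z_0 \in K$. By \eqref{eqn:Old}, the maps $X$ and $X'$ have a common limit. We keep the letters $w, w', u, X, Z, Z'$ for the limits. Then $w, w' \in K$ have the same past, and $u \in E(w)$ is nonzero.

Property (L1) and the continuity of $\kappa$ on $K$ give
\[
\kappa_w \propto (ZX^{-1})_*\kappa_{z_0}, \qquad \kappa_{w'} \propto (Z'X^{-1})_*\kappa_{z_0}.
\]
In the limit, \eqref{eqn:Derivative} and \eqref{eqn:Displacement} hold for all $p$ without the terms $o(1)$. By Proposition~\ref{pro:Leaves}, the $M$-coordinate of $w'$ is $\Phi_w(u)$, and $Z' = D\Phi_w(u)Z$. Consequently,
\[
\kappa_{w'} \propto D\Phi_w(u)_*\kappa_w.
\]
On the other hand, (L2) and Proposition~\ref{pro:Leaves}(2) show that $\kappa_{w'}$ is proportional to the image of $\kappa_w$ under $v \mapsto D\Phi_w(u)(v - u)$. Hence $u \in \Sigma(w)$. This contradicts the fact that $\Sigma = \{0\}$ on $K$.
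\end{proof}

\section{General theorems: proofs}
\label{sec:General}

\subsection{The decomposability bundle}
Let $\eta$ be a finite Borel measure on $\R^d$. Consider the measures $\int \eta_t \, dt$ that are absolutely continuous with respect to $\eta$, where each $\eta_t$ is absolutely continuous with respect to length on a rectifiable curve. Alberti--Marchese \cite[\S 2]{AM16} showed that there is a smallest Borel field of subspaces $V(\eta, x)$, defined $\eta$-a.e., with the following property. For every such decomposition and a.e.\ $t$, it contains the tangent line of the $t$-th curve at $\eta_t$-a.e.\ point. We use two facts about this \emph{decomposability bundle}.

\begin{theorem}[Alberti--Marchese, De Philippis--Rindler]
\label{thm:DPR}
The following holds.
\begin{enumerate}
\item If $\eta'$ is absolutely continuous with respect to $\eta$, then $V(\eta', x) = V(\eta, x)$ for $\eta'$-a.e.\ $x$.
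\item If $V(\eta, x) = \R^d$ for $\eta$-a.e.\ $x$, then $\eta$ is absolutely continuous.
\end{enumerate}
\end{theorem}

Property (1) is the strong locality principle \cite[Proposition 2.9]{AM16}. Under the hypothesis of (2), every Lipschitz function is differentiable $\eta$-a.e.\ by \cite[Theorem 1.1]{AM16}, and the conclusion is then \cite[Theorem 1.14]{DR16}. The definition of $V$ is natural under $C^1$ diffeomorphisms. So it extends to measures on $M$, as does the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We may assume that $\nu$ is non-atomic. By Theorem~\ref{thm:Drift}, we can choose measurably a unit vector $u(z)$ with $\R u(z) \subset \Sigma(z)$. Translation by $tu(z)$ multiplies $\kappa_z$ by $e^{c(z)t}$ for some $c(z) \in \R$. Hence $\kappa_z$ is an integral of absolutely continuous measures on the lines parallel to $u(z)$.

The map $\Phi_z$ sends these lines to $C^1$ curves. By (L3), and since $\hat{\nu}$ projects to $\nu$, the measure $\nu$ is an integral of absolutely continuous measures on $C^1$ curves. Thus $V(\nu, x) \neq 0$ for $\nu$-a.e.\ $x$.

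For each $s \in S$, stationarity gives $s_*\nu \leq \mu(s)^{-1}\nu$. By naturality and Theorem~\ref{thm:DPR}(1),
\[
Ds(x)V(\nu, x) = V(s_*\nu, sx) = V(\nu, sx) \qquad \text{for $\nu$-a.e.\ } x.
\]
The dimension of $V(\nu, x)$ is a.e.\ constant by ergodicity. Irreducibility now forces $V(\nu, x) = T_xM$ almost everywhere. Theorem~\ref{thm:DPR}(2) finishes the proof.
\end{proof}

\subsection{Proofs of the remaining statements}
\label{subsec:Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:Conservative}]
The exponents have sum $0$, so $\lambda_1 > 0$ and Theorem~\ref{thm:Main} applies. A finitely supported ergodic stationary measure is uniform on a finite orbit, and so it is invariant. Otherwise, $\nu$ has a density $f$ with $f = \sum_s \mu(s)f \circ s^{-1}$. The functions $\sqrt{f \circ s^{-1}}$ all have the same integral as $\sqrt{f}$. Strict concavity of the square root gives $f \circ s^{-1} = f$ for all $s \in S$. By ergodicity, $f$ is constant on its support.
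\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:UE}]
An ergodic invariant measure $\nu$ is an ergodic stationary measure. Uniform expansion in dimension $1$ gives $\lambda_1 > 0$.

Suppose that $\nu$ is not strongly irreducible. Then there is an invariant field of nonempty finite sets of $k$-planes, for some $1 \leq k \leq d - 1$. The uniform measures on these sets define an $\langle S\rangle$-invariant probability measure $\tilde{\nu}$ on the Grassmann bundle. The function
\[
J(h) = \int \log\det(Dh|_V) \, d\tilde{\nu}(V)
\]
is a homomorphism from $\langle S\rangle$ to $\R$. As $\mu$ is symmetric, $\int J \, d\mu^{*n} = 0$ for all $n$. This contradicts uniform expansion in dimension $k$. So Theorem~\ref{thm:Main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Perturbation}]
Let $\mu_0 = \frac{1}{2r}\sum_i (\delta_{g_i} + \delta_{g_i^{-1}})$. In a right invariant frame on $G/\Lambda$, the derivative of the translation by $g$ is $\Ad_g$. Fix $1 \leq k < \dim G$ and decompose $\bigwedge^k\mathfrak{g}$ into irreducible representations.

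A nonzero decomposable $k$-vector is not $G$-fixed, because $\mathfrak{g}$ has no nonzero proper ideal. By compactness of the Grassmannian, every unit decomposable $\omega$ therefore has a component of norm $\gg 1$ in some nontrivial irreducible summand. On each such summand, the group $\langle g_1, \dotsc, g_r\rangle$ is strongly irreducible and unbounded, with determinant $1$.

By Furstenberg's theorem \cite[Chapter 4]{BQ16}, the averages $\frac{1}{n}\int \log|hv| \, d\mu_0^{*n}(h)$ converge to a positive number, uniformly over the unit vectors $v$ of the summand. Hence $\int \log|h\omega| \, d\mu_0^{*n}(h) > 0$ for all large $n$, uniformly in $\omega$. Thus $\mu_0$ is uniformly expanding in dimensions $1, \dotsc, \dim G - 1$. Since this is a $C^1$-open condition, it also holds for $\frac{1}{2r}\sum_i(\delta_{f_i} + \delta_{f_i^{-1}})$. Corollary~\ref{cor:UE} now gives the theorem.
\end{proof}

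\begin{thebibliography}{BFLM11}

\bibitem[AM16]{AM16} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. \textbf{26} (2016), 1--66.

\bibitem[BQ11]{BQ11} Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. \textbf{174} (2011), 1111--1162.

\bibitem[BQ16]{BQ16} Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BFLM11]{BFLM11} J.~Bourgain, A.~Furman, E.~Lindenstrauss, and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem[BEFR25]{BEFR25} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, preprint, 2025.

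\bibitem[BLOR25]{BLOR25} A.~Brown, H.~Lee, D.~Obata, and Y.~Ruan, \emph{Absolute continuity of stationary measures for random surface dynamics}, arXiv:2510.26194.

\bibitem[BRH17]{BRH17} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. \textbf{30} (2017), 1055--1132.

\bibitem[DR16]{DR16} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal{A}$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem[EM18]{EM18} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2, \R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018), 95--324.

\bibitem[GW07]{GW07} A.~Gorodnik and B.~Weiss, \emph{Distribution of lattice orbits on homogeneous varieties}, Geom. Funct. Anal. \textbf{17} (2007), 58--115.

\bibitem[KS17]{KS17} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. \textbf{11} (2017), 341--368.

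\bibitem[LY85]{LY85} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. \textbf{122} (1985), 540--574.

\bibitem[LS24]{LS24} Z.~Lin and P.~Sarkar, \emph{Finitary estimates for the distribution of lattice orbits in homogeneous spaces I: Riemannian metric}, arXiv:2403.01041.

\bibitem[Lin06]{Lin06} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem[LQ95]{LQ95} P.-D.~Liu and M.~Qian, \emph{Smooth ergodic theory of random dynamical systems}, Lecture Notes in Math. 1606, Springer, 1995.

\bibitem[Rat91]{Rat91} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

\end{thebibliography}
\end{document}
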